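# An elementary $\sqrt n$ lower bound in the weak (1,1) inequality for cubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Theta_n$ be the best constant in the weak $(1,1)$ inequality for the centered maximal function over cubes in $\mathbb R^n$. We prove that $\Theta_n\ge \sqrt n/75$. This contains Aubrun's bound $c(\varepsilon)(\log n)^{1-\varepsilon}$ and improves the bound $cn^{1/4}$ of Iakovlev and Strömberg. The proof is a one-page volume computation for an explicit finite set of point masses. Its only outside ingredient is Stirling's formula.

## 1. Introduction

Write $|E|$ for Lebesgue measure, and $Q(z,\ell)$ for the closed axis-parallel cube in $\mathbb R^n$ with center $z$ and side length $\ell$. For a finite positive Borel measure $\mu$, put
$$
M\mu(z)=\sup_{\ell>0}\frac{\mu(Q(z,\ell))}{\ell^n}.
$$
Let $\Theta_n$ be the least constant such that
$$
L\,|\{M\mu>L\}|\le \Theta_n\,\mu(\mathbb R^n)
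$$
for all such $\mu$ and all $L>0$.

**Known results.** Stein and Strömberg [6] proved that $\Theta_n=O(n\log n)$ and asked whether there is a bound independent of $n$. Aldaz [1] showed that $\Theta_n\to\infty$. Aubrun [2] proved that
$$
\Theta_n\ge c(\varepsilon)(\log n)^{1-\varepsilon}\qquad(0<\varepsilon<1).
$$
Iakovlev and Strömberg [4] improved this to $\Theta_n\ge cn^{1/4}$, which is, to my knowledge, the best previous lower bound. Deleaval, Guédon and Maurey [3, Section 9] survey these results and give a version of the last proof.

**The new result.**

> **Theorem.** For every $n\ge1$, we have $\Theta_n\ge \sqrt n/75$.

Since $(\log n)^{1-\varepsilon}\le\max(1,\log n)\le\sqrt n$, Aubrun's theorem follows for all $n$ and $\varepsilon$, with $c(\varepsilon)=1/75$.

**What makes the proof simpler.** The earlier proofs test the inequality on a large piece of the lattice $\mathbb Z^n$, an example that goes back to Menárguez and Soria [5]. They must find a good side length for each point, and then estimate a union of overlapping sets coming from different side lengths. For this union, Aldaz uses the central limit theorem and bounds on pairwise intersections. Aubrun uses the Brownian bridge, the Komlós–Major–Tusnády coupling and an iterated-logarithm estimate.

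We keep the idea, used in [1], of taking a product set and counting the coordinates in which a cube catches an extra point. We change the set in two ways.

1. We put it in a coordinate subspace. The distance from a point to that subspace then prescribes the side length, so the sets coming from different side lengths are disjoint.
2. We replace $\mathbb Z$ by an arithmetic progression continued by a geometric one. Every average that we use then equals $1$, and the volume of each set has an exact formula.

No limit theorem, overlap estimate, optimization over side lengths or truncation is needed.

## 2. Proof of the theorem

Letting $L\uparrow1$ in the definition of $\Theta_n$ gives
$$
|\{M\mu\ge1\}|\le\Theta_n\,\mu(\mathbb R^n). \tag{1}
$$
Taking $\mu=\delta_0$ shows that $\Theta_n\ge1$, so we may assume $n\ge100$.

### The measure

Put
$$
k=\lceil n/6\rceil,\qquad d=n-k,\qquad \lambda=2^{1/n},\qquad m=\Big\lceil\frac1{\lambda-1}\Big\rceil .
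$$
Since $1/(\lambda-1)\le n/\log2<1.45\,n$, we have $m+3k<1.95\,n+4<2n$. Hence
$$
m+k<2d. \tag{2}
$$
Let $A=\{a_0<a_1<\dots<a_{2d-1}\}$ consist of the first $2d$ terms of the sequence
$$
0,\ 1,\ 2,\ \dots,\ m,\ m\lambda,\ m\lambda^2,\ m\lambda^3,\ \dots
$$
Let $\mu$ be the counting measure on $A^d\times\{0\}\subset\mathbb R^d\times\mathbb R^k$. Its total mass is $(2d)^d$.

### A count on the line

Fix $j\in\{1,\dots,k\}$ and let $\ell=\lambda^j$. Thus $1<\ell<2$ and $\ell^n=2^j$. For $t\in\mathbb R$, let $N(t)$ be the number of points of $A$ in $[t-\ell/2,\,t+\ell/2]$. We claim that
$$
|\{N=2\}|=j\ell,\qquad |\{N=1\}|=2(d-j)\ell. \tag{3}
$$

The first $m$ gaps between consecutive points of $A$ equal $1$. By the choice of $m$ we have $1\le m(\lambda-1)\le\lambda$, so the later gaps satisfy
$$
a_{m+i}-a_{m+i-1}=m(\lambda-1)\lambda^{i-1}\in[\lambda^{i-1},\lambda^{i}].
$$
By (2), there are at least $m+j$ gaps. The first $m+j$ of them are at most $\ell$, and the others are at least $\ell$. All gaps are at least $1$ and $\ell<2$, so $N\le2$ everywhere.

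The set of $t$ whose interval contains both ends of a gap of length $g$ has measure $\max(\ell-g,0)$. These sets are disjoint, since $N\le2$. Therefore
$$
|\{N=2\}|=\sum_{i=1}^{m+j}\big(\ell-(a_i-a_{i-1})\big)=(m+j)\ell-a_{m+j}=j\ell,
$$
because $a_{m+j}=m\ell$. The second formula in (3) follows from
$$
|\{N=1\}|+2\,|\{N=2\}|=\int_{\mathbb R}N=2d\ell .
$$

### Disjoint pieces of the level set

With the same $j$, $\ell$ and $N$, define
$$
\begin{aligned}
E_j&=\{x\in\mathbb R^d:\ N(x_i)=2\text{ for exactly }j\text{ indices }i,\text{ and }N(x_i)=1\text{ for the others}\},\\
S_j&=\{y\in\mathbb R^k:\ \lambda^{j-1}<2\|y\|_\infty\le\lambda^j\}.
\end{aligned}
$$
If $z\in E_j\times S_j$, the cube $Q(z,\ell)$ contains exactly $2^j$ points of $A^d\times\{0\}$. Its volume is also $2^j$. Hence
$$
M\mu\ge1\quad\text{on }E_j\times S_j.
$$

By (3),
$$
|E_j|=\binom dj(j\ell)^j\big(2(d-j)\ell\big)^{d-j}=(2d)^d\,\frac{\ell^d}{2^j}\,b_j,
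\qquad\text{where}\quad
b_j=\binom dj\frac{j^j(d-j)^{d-j}}{d^d}.
$$
Also $|S_j|=\ell^k(1-\lambda^{-k})$. Since $\ell^{d+k}=2^j$, we obtain
$$
|E_j\times S_j|=(1-2^{-k/n})\,b_j\,\mu(\mathbb R^n).
$$
The shells $S_1,\dots,S_k$ are disjoint, and so are the sets $E_j\times S_j$. Thus (1) gives
$$
\Theta_n\ge(1-2^{-k/n})\sum_{j=1}^k b_j. \tag{4}
$$

### The sum

Stirling's inequalities state that $\sqrt{2\pi q}\,(q/e)^q\le q!\le e\sqrt q\,(q/e)^q$ for every integer $q\ge1$. For $1\le j\le k<d$, they give
$$
b_j\ge\frac{\sqrt{2\pi}}{e^2}\sqrt{\frac d{j(d-j)}}\ge\frac1{3\sqrt j}\ge\frac1{3\sqrt k}.
$$
Finally, $k\ge n/6$ and $1-2^{-1/6}>1/10$. So (4) yields
$$
\Theta_n\ge\frac{\sqrt k}{30}\ge\frac{\sqrt n}{30\sqrt6}\ge\frac{\sqrt n}{75}.\qquad\blacksquare
$$

## 3. Remarks

**Functions in place of measures.** The same bound holds if the inequality is tested only on indicator functions of sets. For $0<\delta<1$, spread each atom of $\mu$ uniformly over the cube of side $\delta$ centered at it. These cubes are disjoint, so the resulting density $f$ is a multiple of an indicator function, and $\|f\|_1=\mu(\mathbb R^n)$. Using side length $\lambda^j+\delta$ in place of $\lambda^j$ gives $Mf\ge(1+\delta)^{-n}$ on $E_j\times S_j$. Letting $\delta\to0$ recovers (4).

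**Why this set works.** The function $N/(2d\ell)$ is a probability density on $\mathbb R$. By (3), it gives the event $\{N=2\}$ probability $j/d$. Among $d$ independent coordinates, the expected number with $N=2$ is therefore $j$. This is exactly the number needed for a cube of volume $2^j$ to have average $1$.

The quantity $b_j$ is the probability that this binomial variable equals its mean, so it is at least of order $n^{-1/2}$. The geometric part of $A$ makes the mean equal to $j$ for about $n/6$ values of $j$ at once, which produces $\sqrt n$. There is room for the $k$ extra coordinates in (2) because $2\log2>1$.

## References

[1] J. M. Aldaz, *The weak type (1,1) bounds for the maximal function associated to cubes grow to infinity with the dimension*, Ann. of Math. (2) **173** (2011), 1013–1023.

[2] G. Aubrun, *Maximal inequality for high-dimensional cubes*, Confluentes Math. **1** (2009), 169–179.

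[3] L. Deleaval, O. Guédon and B. Maurey, *Dimension free bounds for the Hardy–Littlewood maximal operator associated to convex sets*, Ann. Fac. Sci. Toulouse Math. (6) **27** (2018), 1–198.

[4] A. S. Iakovlev and J.-O. Strömberg, *Lower bounds for the weak type (1,1) estimate for the maximal function associated to cubes in high dimensions*, Math. Res. Lett. **20** (2013), 907–918.

[5] M. T. Menárguez and F. Soria, *Weak type (1,1) inequalities of maximal convolution operators*, Rend. Circ. Mat. Palermo (2) **41** (1992), 342–352.

[6] E. M. Stein and J.-O. Strömberg, *Behavior of maximal functions in $\mathbb R^n$ for large $n$*, Ark. Mat. **21** (1983), 259–269.
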